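\documentclass[11pt]{amsart}

\usepackage{amsmath}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{que}[thm]{Question}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}

\newcommand{\Z}{\mathbf{Z}}

\begin{document}
\title{Minimal dilatation of rotationless pseudo-Anosov maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In every genus, we determine the minimal dilatation among pseudo-Anosov maps that fix all their separatrices, and we show that the minimiser is unique. The result follows from a sharp lower bound for the dilatation of an arbitrary pseudo-Anosov map in terms of the periods of its separatrices. We also obtain the smallest expansion factor of a primitive loop in a labelled Rauzy diagram, for every number of intervals.
\end{abstract}
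\maketitle

\section{Introduction}

By Thurston's classification~\cite{Th}, an irreducible mapping class of infinite order is represented by a \emph{pseudo-Anosov} map $\phi$. Such a map preserves two transverse measured foliations and scales their measures by $\lambda$ and $\lambda^{-1}$, where $\lambda>1$ is the \emph{dilatation}. We call the singularities and the punctures \emph{marked points}; on the closed torus, we mark a fixed point. A \emph{separatrix} is a half-leaf of the unstable foliation that starts at a marked point, and $\phi$ is \emph{rotationless} if it maps every separatrix to itself. Unless stated otherwise, surfaces are oriented and of finite type, and maps preserve the orientation.

All maps arising from Penner's construction~\cite{Pe} are rotationless, and Liechti found the minimal dilatation among them for every closed surface~\cite{Li}. Penner conjectured that his construction yields a power of every pseudo-Anosov map, but Shin and Strenner showed that it does not~\cite{ShSt}. On the other hand, every pseudo-Anosov map has a rotationless power. In this article, we solve the minimal dilatation problem for this larger class.

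\begin{thm}
\label{rotationless}
On the closed surface $\Sigma_g$ of genus $g\ge1$, the dilatation $\lambda$ of a rotationless pseudo-Anosov map satisfies
$$\sqrt{\lambda}-\frac{1}{\sqrt{\lambda}}\ \ge\ 2\cos\left(\frac{\pi}{2g+1}\right).$$
Equality holds for exactly one conjugacy class, the alternating-sign Coxeter mapping class of the Dynkin diagram $A_{2g}$.
\end{thm}

The minimum is Liechti's number $\lambda_g$, which increases to $3+2\sqrt2$. The lower bound is a special case of an inequality that holds for all pseudo-Anosov maps, with arbitrary singularities.

\begin{thm}
\label{general}
Let $\phi$ be a pseudo-Anosov map with dilatation $\lambda$. Suppose that its separatrices form $k$ orbits, the longest of which has length $m$. Then
$$\lambda^{m/2}-\lambda^{-m/2}\ \ge\ 2\cos\left(\frac{2\pi}{k+4}\right).$$
Furthermore, if $\lambda^m<3+2\sqrt2$, then there is a Dynkin diagram $\Gamma$ of type $A$, $D$ or $E$, with $n$ vertices and Coxeter number $h$, such that
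\begin{enumerate}
\item[(i)] $k=2n-2$ and $\lambda^{m/2}-\lambda^{-m/2}\ge 2\cos(\pi/h)$,
\item[(ii)] every marked point has an even number of prongs,
\item[(iii)] the marked points form at most three orbits, and at most two if $\Gamma$ is of type $A$.
\end{enumerate}
\end{thm}

The first inequality is sharp for every even $k$, by Proposition~\ref{examples}. Since Veech's construction~\cite{Ve} turns loops in labelled Rauzy diagrams into rotationless maps, we also find the most slowly expanding interval exchanges that are periodic under labelled Rauzy--Veech induction. For two intervals, this is the golden rotation.

\begin{cor}
\label{rauzy}
Let $d\ge2$. Among all primitive closed paths in labelled Rauzy diagrams on $d$ letters, the smallest Perron--Frobenius eigenvalue $\theta$ is given by $\sqrt\theta-1/\sqrt\theta=2\cos(\pi/(d+1))$.
\end{cor}

The closest earlier lower bounds are the following. For a rotationless map with orientable foliations, the Lefschetz formula, used as in~\cite{LT}, gives $\lambda+\lambda^{-1}\ge 4-1/g$. In comparison, $\lambda_g+\lambda_g^{-1}$ tends to $6$. Boissy and Lanneau proved $\lambda\ge2$ for maps in hyperelliptic components that fix a separatrix~\cite{BL1}. Hironaka and Tsang~\cite{HT} and Tsang~\cite{Ts} bound $\lambda^{|\chi|}$ from below for fully-punctured maps. Boissy and Lanneau recently bounded $\lambda^{|\chi|+l}$ for fully-punctured maps that preserve oriented foliations, where $l$ is the period of a separatrix~\cite{BL2}. For rotationless maps, these normalised bounds on $\lambda$ tend to $1$ as the genus grows.

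\begin{remark}
Theorem~\ref{rotationless} does not follow from~\cite{Li} by showing that rotationless maps of small dilatation arise from Penner's construction, because this is false. The Salem number $1.722\ldots$ is the dilatation of a map of $\Sigma_2$ that has a single six-pronged singularity and preserves oriented foliations~\cite{LT}. Its cube is rotationless, with dilatation $5.10\ldots<3+2\sqrt2$. This number has Galois conjugates on the unit circle, so no power of the map arises from Penner's construction~\cite{ShSt}.
\end{remark}

\begin{remark}
Hironaka's golden ratio conjecture~\cite{Hi} predicts that the $g$-th power of the minimal dilatation on $\Sigma_g$ tends to $\frac{3+\sqrt5}{2}\approx2.618$. We do not settle this conjecture. However, Theorem~\ref{general} gives the predicted lower bound for all maps whose separatrices have short periods. A map of $\Sigma_g$ has at least $4g-2$ separatrices. So if $m\le\frac43(g-1)$, then $k\ge4$ and $\lambda^m\ge2+\sqrt3$, whence $\lambda^{g-1}>2.68$. If some singularity has an odd number of prongs, then $m\le1.83\,g$ already implies $\lambda^g>2.62$.
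\end{remark}

\subsection{Outline}
Section~\ref{coxeter} recalls the Coxeter mapping classes that realise our bounds. In Section~\ref{staircases}, we consider the saddle connections that span empty rectangles, and we derive an inequality between the areas of these rectangles. The saddle connections in question are the edges of Agol's veering triangulation~\cite{Ag}, as described by Gu\'eritaud~\cite{Gu}. They are also the best approximations of Delecroix and Ulcigrai~\cite{DU}, and their areas were used by Boshernitzan and Delecroix to study Lagrange spectra~\cite{BD}. The main step is in Section~\ref{dynkin}. We show that for $\lambda^m<3+2\sqrt2$, the area inequality forces the saddle connections to be organised along a tree. As in~\cite{Le, Li}, the Dynkin diagrams then enter as the trees of spectral radius less than two. Sections~\ref{iet} and~\ref{punctures} treat interval exchanges, punctured surfaces and nonorientable surfaces.

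\section{Coxeter mapping classes}
\label{coxeter}

Let $\Gamma$ be a tree with $n\ge2$ vertices, and let $\rho(\Gamma)$ be the spectral radius of its adjacency matrix. By a theorem of Smith~\cite{Sm}, $\rho(\Gamma)<2$ holds exactly for the Dynkin diagrams of type $A$, $D$ and $E$. In this case $\rho(\Gamma)=2\cos(\pi/h)$, where the Coxeter number $h$ equals $n+1$ for $A_n$, equals $2n-2$ for $D_n$, and equals $12$, $18$, $30$ for $E_6$, $E_7$, $E_8$. The affine diagrams $\widetilde D_n$ have spectral radius $2$.

Plumb $n$ annuli with the pattern of $\Gamma$, and cap off each boundary component with a disc containing a marked point. If $\nu$ is the size of a maximum matching of $\Gamma$, the intersection form of the plumbing has rank $2\nu$. So the resulting surface has genus $\nu$ and $n+1-2\nu$ marked points. The bipartition of $\Gamma$ divides the cores of the annuli into two multicurves $\alpha$ and $\beta$. Following~\cite{Li}, we call the product $T_\alpha T_\beta^{-1}$ of multitwists an \emph{alternating-sign Coxeter mapping class} of $\Gamma$.

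\begin{prop}
\label{examples}
The map $T_\alpha T_\beta^{-1}$ is a rotationless pseudo-Anosov map with $2n-2$ separatrices. Its dilatation satisfies $\sqrt\lambda-1/\sqrt\lambda=\rho(\Gamma)$.
\end{prop}

\begin{proof}
We use Thurston's construction~\cite{Th}. The surface is tiled by $n-1$ rectangles, whose side lengths are the entries of a Perron--Frobenius eigenvector of $\Gamma$ and whose corners are the marked points. The two multitwists are affine, with derivatives
$$\begin{pmatrix}1&\rho(\Gamma)\\0&1\end{pmatrix}\quad\text{and}\quad\begin{pmatrix}1&0\\ \rho(\Gamma)&1\end{pmatrix}.$$
Their product has trace $2+\rho(\Gamma)^2$, which gives the dilatation. One multitwist fixes the horizontal sides of the rectangles, and the other fixes the vertical sides. Hence both map each lower left and each upper right corner into itself. Each of these $2n-2$ corners contains exactly one separatrix, and there are no other separatrices.
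\end{proof}

For $\Gamma=A_n$, we have $m=1$ and $k=2n-2$, so equality holds in Theorem~\ref{general}.

\begin{remark}
The bound is also approached by maps whose dilatations tend to $1$. For odd $n$, the punctured mapping torus of the $A_n$ example has two cusps, so its fibered face has positive dimension. The number $k$ is the same for all fibrations in this face, and the lengths of the $k$ orbits are linear functions of the cohomology class. By a theorem of Fried~\cite{Fr}, $\lambda^m$ is therefore continuous on the open face.
\end{remark}

\section{A dilatation bound from staircases}
\label{staircases}

Let $\phi$ be as in Theorem~\ref{general}, and set
$$\mu=\lambda^{m/2}-\lambda^{-m/2}.$$
Then $\lambda^m<3+2\sqrt2$ is equivalent to $\mu<2$. We fill in the punctures and write $Z$ for the set of marked points. The invariant foliations define a flat metric in which $\phi$ is affine with derivative $\pm\mathrm{diag}(\lambda,\lambda^{-1})$. A \emph{saddle connection} is a straight segment that meets $Z$ exactly in its endpoints. No saddle connection is horizontal or vertical, since $\phi$ or $\phi^{-1}$ would make it arbitrarily short.

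A Euclidean polygon is \emph{empty} if its interior is isometrically immersed in the complement of $Z$. All rectangles have horizontal and vertical sides. An \emph{edge} is a saddle connection $e$ that is the diagonal of an empty rectangle. We write $u(e)$ for the square root of the area of this rectangle. The map $\phi$ permutes the edges and preserves $u$.

The horizontal and vertical directions divide a neighbourhood of a $p$-pronged marked point into $2p$ \emph{quadrants}. We write $\sigma Q$ for the quadrant that follows $Q$ counterclockwise. Edges and quadrants are \emph{red} if they have positive slope and \emph{blue} otherwise. Colours are preserved by $\phi$ and exchanged by $\sigma$.

\begin{lem}
\label{stair}
The edges starting in a quadrant $Q$, ordered clockwise, form a bi-infinite sequence $(e_i)$. If $e_i$ ends in the quadrant $R_i$, then there is an edge $s_i$ joining $\sigma R_i$ to $\sigma^{-1}R_{i+1}$. If $Q$ has period $P$, then $\phi^P$ shifts the sequence by $d\ge1$ places in one direction or the other, and for every $j$ we have
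\begin{equation}
\label{area}
(\lambda^{P/2}-\lambda^{-P/2})\,u(e_j)\ \ge\ u(s_j)+\cdots+u(s_{j+d-1}).
\end{equation}
If equality holds, then $s_j,\dots,s_{j+d-1}$ are parallel.
\end{lem}

We call $(e_i)$ the \emph{staircase} of $Q$, and the $s_i$ its \emph{steps}.

\begin{proof}
Rotate the picture so that $Q$ is the first quadrant of the $(x,y)$-plane. There is no empty half-infinite horizontal or vertical strip. Indeed, the images of such a strip under powers of $\phi$ would contain arbitrarily large empty discs, whereas the surface has finite diameter. Hence every empty rectangle $(0,x)\times(0,y)$ can be extended to the right until a marked point appears in the interior of its right side. This point is unique, and it is the end of an edge starting in $Q$. In particular, such edges exist.

Now suppose that $(x,y)$ is itself the end of an edge. Then the marked point $(x',y')$ found in this way satisfies $x'>x$ and $y'<y$, and the rectangle $(0,x')\times(0,y)$ is empty. No edge starting in $Q$ has width strictly between $x$ and $x'$. If its height were less than $y$, its end would lie in this rectangle. If its height were greater than $y$, its own rectangle would contain $(x,y)$. So $(x',y')$ is the end of the next edge. The empty rectangle $(x,x')\times(y',y)$ shows that the segment from $(x,y)$ to $(x',y')$ is an edge as well. The two edges from the origin arrive in the south-west quadrants of their ends. The new edge leaves $(x,y)$ in the south-east quadrant and arrives at $(x',y')$ in the north-west quadrant, as claimed.

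One of the maps $\phi^{\pm P}$ acts on $Q$ by $(x,y)\mapsto(\lambda^Px,\lambda^{-P}y)$. Since there are only finitely many saddle connections of bounded length, the edges form a bi-infinite sequence, which this map shifts by some $d\ge1$. Let $e_j$ end at $(x,y)$. The widths of $s_j,\dots,s_{j+d-1}$ add up to $(\lambda^P-1)x$, and their heights add up to $(1-\lambda^{-P})y$. The Cauchy--Schwarz inequality now gives~(\ref{area}) and its equality case.
\end{proof}

We record the staircases up to the action of $\phi$. A \emph{letter} is a $\phi$-orbit of quadrants. There are $2k$ letters, and $\sigma$ permutes them. For a letter $q$, choose a quadrant in $q$ and let $W(q)$ be the cyclic word whose letters are the orbits of $R_1,\dots,R_d$. Let $N(q,r)$ be the number of occurrences of $r$ in $W(q)$. We say that $q$ and $r$ are \emph{adjacent}, written $q\sim r$, if $N(q,r)>0$.

The equivalence classes of the relation generated by adjacency are called \emph{classes}, and $[q]$ denotes the class of $q$. All letters of a word lie in one class. Both ends of an edge lie in the same class, so every edge belongs to a class. There are finitely many orbits of edges, and we let $u(X)$ be the smallest value of $u$ on the edges of a class $X$. The edges that attain it are called \emph{minimal}. Finally, let $\Gamma$ be the simple graph whose vertices are the classes, with $[r]$ joined to $[\sigma r]$ for every letter $r$.

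\begin{lem}
\label{words}
The words have the following properties.
\begin{enumerate}
\item[(W1)] We have $N(q,r)=N(r,q)$, and $N(q,q)$ is even. In particular, every letter occurs in some word.
\item[(W2)] If $r$ is followed by $r'$ in some word, then $\sigma r\sim\sigma^{-1}r'$.
\item[(W3)] The graph $\Gamma$ is connected, and $[\sigma r]\ne[r]$ for every letter $r$.
\item[(W4)] If an end of a minimal edge of the class $X$ lies in $q$, then
$$\mu\,u(X)\ \ge\ \sum_{r}N(q,r)\,u([\sigma r]).$$
\end{enumerate}
\end{lem}

\begin{proof}
The number $N(q,r)$ counts the $\phi$-orbits of oriented edges from $q$ to $r$. Reversal of edges is an involution on these orbits. It has no fixed orbit, since nontrivial powers of $\phi$ change widths. This proves (W1). Property (W2) is part of Lemma~\ref{stair}. Property (W4) follows from~(\ref{area}), since $P\le m$ and the step $s_i$ belongs to the class of $\sigma R_i$. Adjacent letters have the same colour, so $[\sigma r]\ne[r]$.

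If $\Gamma$ were disconnected, $Z$ would split into two nonempty sets not joined by any edge. A shortest path between these sets is a saddle connection $e$, and we claim that it is an edge. On either side of $e$, consider the triangles with base $e$ whose apex moves from the midpoint of $e$ to the corner of the rectangle spanned by $e$. At first these triangles are empty. If this ever ceased to be the case, a marked point other than the ends of $e$ would appear on a side of one of them. This point would be at distance less than the length of $e$ from both ends of $e$, contradicting the choice of $e$. So the rectangle is empty.
\end{proof}

\section{Dynkin diagrams}
\label{dynkin}

The sum in (W4) does not come from a symmetric matrix in general. The following proposition recovers symmetry when $\mu<2$.

\begin{prop}
\label{tree}
Suppose that $\mu<2$. Then $\Gamma$ is a tree, and every class $X$ is the disjoint union of two sets $C$ and $C'$ with the following properties.
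\begin{enumerate}
\item[(a)] Two letters of $X$ are adjacent if and only if one lies in $C$ and the other in $C'$.
\item[(b)] The map $r\mapsto[\sigma r]$ is a bijection from $C$ to the set of neighbours of $X$ in $\Gamma$, and likewise for $C'$.
\end{enumerate}
\end{prop}

\begin{proof}
Order the classes linearly so that $u$ is non-decreasing. Call a letter $r$ \emph{initial} if $[\sigma^{-1}r]$ comes later than $[r]$, and \emph{final} if $[\sigma r]$ comes later than $[r]$. We call a class $Y$ \emph{pendant} if it has exactly two initial letters $a,a'$ and exactly two final letters $b,b'$, which can be named so that
\begin{itemize}
\item $a\not\sim b$ and $a'\not\sim b'$,
\item $\sigma b\sim\sigma^{-1}a$,
\item the letters $\sigma^{-1}a$, $\sigma^{-1}a'$, $\sigma b$ and $\sigma b'$ lie in a single class, the \emph{parent} of $Y$.
\end{itemize}
A letter may be both initial and final. The parent is the only neighbour of $Y$ that comes later than $Y$, and we call $Y$ a \emph{child} of it. The ordered pairs
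\begin{equation}
\label{dominoes}
(\sigma^{-1}a,\ \sigma b')\quad\text{and}\quad(\sigma^{-1}a',\ \sigma b)
\end{equation}
are the two \emph{dominoes} of $Y$.

\smallskip
\emph{Step 1. In any word, the two letters of a domino only occur together, the first followed by the second.}
Suppose that $\sigma^{-1}a$ is followed by $r'$. By (W2), the letter $\sigma^{-1}r'$ is adjacent to $a$, so it lies in $Y$. It is final, because $r'$ lies in the same class as $\sigma^{-1}a$, which is the parent. As $a\not\sim b$, we get $r'=\sigma b'$. In the same way, if $r$ precedes $\sigma b'$, then $\sigma r$ is an initial letter of $Y$ adjacent to $b'$, and so $r=\sigma^{-1}a$. The other domino is treated identically.

\smallskip
We now show by induction that all classes but the last are pendant. Let $X$ be a class such that all earlier classes are pendant.

\smallskip
\emph{Step 2. The class $X$ consists of at most two chains.}
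If $r\in X$ is not final, then $\sigma r$ is an initial letter of an earlier class, which is therefore a child of $X$. So $r$ is the first letter of exactly one domino of a child. Similarly, a letter of $X$ that is not initial is the second letter of exactly one domino of a child. Joining these dominoes end to end partitions $X$ into \emph{chains}. A chain is either \emph{open}, running from an initial letter to a final letter, or \emph{closed}, in which case it is cyclic and has no initial or final letter.

By Step~1, every word in the letters of $X$ is either a concatenation of complete open chains or a power of one closed chain. In particular, two letters $r_1,r_2$ of the same chain satisfy $N(q,r_1)=N(q,r_2)$ for all $q$. By (W1), they are adjacent to the same letters, with the same multiplicities.

Take a minimal edge of $X$, with ends in $q$ and $q'$. Each occurrence of a final letter contributes at least $u(X)$ to the sum in (W4). Since $\mu<2$, each of the words $W(q)$ and $W(q')$ has at most one such occurrence. Let $C$ and $C'$ be the chains of $q$ and $q'$. As $q'$ occurs in $W(q)$, the word $W(q)$ equals $C'$ if this chain is open, and is a power of $C'$ if it is closed. The same holds for $W(q')$ and $C$. Thus every letter of $C$ is adjacent exactly to the letters of $C'$, and conversely. It follows that $X=C\cup C'$.

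\smallskip
\emph{Step 3. If one of the two chains is open, then $X$ is pendant.}
Suppose that $C$ is open, running from $a$ to $b$. Then $N(q',q)=1$. If $C$ and $C'$ were equal, we would get $N(q,q)=1$, contrary to (W1). So they are disjoint.

The letter $\sigma^{-1}a$ occurs in some word, where it is followed by some letter $r'$. By (W2), the letter $\sigma^{-1}r'$ is adjacent to $a$, so it lies in $C'$. It is final, because $[r']=[\sigma^{-1}a]$ comes later than $X$. Hence $C'$ is open as well, say from $a'$ to $b'$, and $[\sigma b']=[\sigma^{-1}a]$.

In the cyclic word $W(q')=C$, the letter $b$ is followed by $a$. So (W2) gives $\sigma b\sim\sigma^{-1}a$, and likewise $\sigma b'\sim\sigma^{-1}a'$. These four letters therefore lie in one class. Finally, $a\not\sim b$ and $a'\not\sim b'$, since no two letters of the same chain are adjacent. Thus $X$ is pendant.

\smallskip
\emph{Step 4. If both chains are closed, then $X$ is the last class, and $C\ne C'$.}
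In this case, $X$ has no later neighbour. Every earlier class has exactly one later neighbour, its parent. So $X$ and its descendants form a connected component of $\Gamma$. By (W3), they are all the classes, and $X$ is the last one.

By (W3) again, $X$ has a child $Y$. Suppose that $C=C'$. By (W1), the word $W(q)$ is then an even power of $C$, and $C$ contains both dominoes of $Y$. So (W4) gives $\mu\,u(X)\ge4u(Y)$. Every word of $Y$ contains a final letter, so (W4) also gives $\mu\,u(Y)\ge u(X)$. Together these imply $\mu\ge2$, a contradiction.

\smallskip
This completes the induction. Every class but the last has exactly one later neighbour, so $\Gamma$ is a tree. In every class the two chains are disjoint, which proves~(a). The two dominoes~(\ref{dominoes}) of a child contain the adjacent letters $\sigma^{-1}a$ and $\sigma b$, so by~(a) they lie in different chains. Thus each chain contains one non-final letter for each child. If the class has a parent, each chain also contains one final letter. This proves~(b).
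\end{proof}

\subsection{Proof of Theorem~\ref{general}}
If $\mu\ge2$, there is nothing to prove. So let $\mu<2$, and let $n$ be the number of vertices of the tree $\Gamma$. By Proposition~\ref{tree}(b), a class of degree $d$ has $2d$ letters. Summing over the tree gives $2k=4(n-1)$. By Proposition~\ref{tree} and (W4), every class $X$ satisfies
\begin{equation}
\label{super}
\mu\,u(X)\ \ge\sum_{Y\text{ a neighbour of }X}u(Y).
\end{equation}
Pairing this inequality with a Perron--Frobenius eigenvector of $\Gamma$ yields $\mu\ge\rho(\Gamma)$. So $\Gamma$ is a Dynkin diagram, and (i) holds. Since $h\ge n+1=(k+4)/2$, the first inequality of the theorem follows.

The cycles of $\sigma$ on the set of letters correspond to the orbits of marked points. The length of the cycle of a $p$-pronged point divides $2p$. Let $C,C'$ be the chains of a pendant class, running from $a$ to $b$ and from $a'$ to $b'$. Let $K,K'$ be the chains of its parent that contain the first and the second domino in~(\ref{dominoes}), respectively. The four transitions
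$$\sigma^{-1}a\mapsto a,\qquad b\mapsto\sigma b,\qquad \sigma^{-1}a'\mapsto a',\qquad b'\mapsto\sigma b'$$
lead from $K$ to $C$, from $C$ to $K'$, from $K'$ to $C'$ and from $C'$ to $K$. Every transition $r\mapsto\sigma r$ is of this form for some pendant class. Starting from the last class and moving outwards along the tree, we can therefore label the chains by $\Z/4\Z$ so that the two chains of a class differ by $2$ and $\sigma$ adds $1$. So all cycles of $\sigma$ have length divisible by four, which proves~(ii).

Each cycle of $\sigma$ determines a closed walk in $\Gamma$. If a letter $r'$ follows $r$ in a word, then $[\sigma^{-1}r']=[\sigma r]$ by (W2). If their class has degree at least two, then $r$ and $r'$ are distinct letters of one chain, so $[\sigma r]\ne[\sigma r']$ by Proposition~\ref{tree}(b). Hence the walk turns back only at the leaves of $\Gamma$. In type $A$, every such walk visits a given leaf, and this leaf has only two letters. In types $D$ and $E$, every such walk passes through the trivalent vertex at least twice, and this vertex has only six letters. This proves~(iii).
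\qed

\subsection{Proof of Theorem~\ref{rotationless}}
We first describe the case of equality.

\begin{prop}
\label{equality}
If $\phi$ is rotationless and $\mu=\rho(\Gamma)<2$, then $\phi$ is an alternating-sign Coxeter mapping class of $\Gamma$.
\end{prop}

\begin{proof}
As $\mu=\rho(\Gamma)$, equality holds in~(\ref{super}) for every class. Let $e$ be a minimal edge of a class $X$, and consider the staircase at either end of $e$. By Lemma~\ref{stair} and Proposition~\ref{tree}, the steps between $e$ and $\phi(e)$ are parallel, and they consist of exactly one minimal edge from each neighbour of $X$. Together with $e$ and $\phi(e)$, they bound an empty triangle. The triangles at the two ends lie on opposite sides of $e$ and of $\phi(e)$, so they fit together to form a maximal flat cylinder $C(e)$. They cover this cylinder only once, because the steps on each of its boundary components are distinct. Every quadrant of the colour of $X$ that points into $C(e)$ contains an end of an edge from one of the two staircases, so it belongs to $X$.

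Let $A=\mathrm{diag}(\lambda,\lambda^{-1})$. Let $v$ be a vector that is parallel to a red minimal edge and spans a rectangle of area one. Then $w=\mu^{-1}(A-1)v$ also spans a rectangle of area one, and $(1-A^{-1})w=\mu v$. In what follows, the vectors of saddle connections are taken up to sign.

If a minimal edge $e$ of $X$ has vector $u(X)v$, then $C(e)$ has circumference vector $\mu\,u(X)w$ and is bounded by minimal edges with vectors $u(Y)w$. If a minimal edge $e$ of $Y$ has vector $u(Y)w$, then $C(\phi^{-1}(e))$ has circumference vector $\mu\,u(Y)v$ and is bounded by minimal edges parallel to $v$. Moving along the tree, we obtain a cylinder $C_X$ for every class $X$. It is parallel to $w$ if $X$ is red, and to $v$ if $X$ is blue. Different classes give different cylinders, as one sees from the quadrants that point into them.

The boundaries of the red cylinders occupy $2(n-1)=k$ sides of saddle connections parallel to $w$. Only $k$ rays parallel to $w$ leave the marked points, so there are no further such sides. Hence the red cylinders fill the surface, and so do the blue ones. A boundary edge of $C_X$ in the class $Y$ crosses $C_Y$ exactly once and enters no other cylinder of that colour. So the core curves intersect with the pattern of $\Gamma$.

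The multitwists in the red and in the blue cylinders, taken with suitable opposite signs, are affine with derivatives
$$(v,w)\mapsto(v+\mu w,\,w)\quad\text{and}\quad(v,w)\mapsto(v,\,w+\mu v).$$
Their product $\psi$ has derivative $A$, and it is rotationless by Proposition~\ref{examples}. Thus $\psi^{-1}\phi$ is an orientation-preserving isometry that fixes a separatrix, and so it is the identity.
\end{proof}

Now let $\phi$ be a rotationless map of $\Sigma_g$ with $s\ge1$ marked points. We have $m=1$, and the Euler--Poincar\'e formula gives
\begin{equation}
\label{count}
k=4g-4+2s\ \ge\ 4g-2.
\end{equation}
So the inequality of Theorem~\ref{rotationless} follows from Theorem~\ref{general}. By Proposition~\ref{examples}, it is attained by the Coxeter mapping class of $A_{2g}$.

Conversely, suppose that equality holds. Then $\mu<2$, and $2g+1\ge h\ge n+1\ge2g+1$ by~(i) and~(\ref{count}). Hence $\Gamma=A_{2g}$ and $\mu=\rho(\Gamma)$. By Proposition~\ref{equality}, $\phi$ is the Coxeter mapping class of a chain of $2g$ curves. Any two ordered chains of $2g$ curves on $\Sigma_g$ are related by an orientation-preserving homeomorphism~\cite[Section~1.3]{FM}, and reversing the chain exchanges its two multicurves. The conjugacy class of $\phi$ is therefore unique.
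\qed

\section{Interval exchanges}
\label{iet}

We recall Veech's construction~\cite{Ve}, following~\cite[Section~3]{BL1}. A primitive closed path in a Rauzy diagram on $d$ letters determines an affine pseudo-Anosov map of a translation surface of genus $g$ with $s$ marked points, where $d=2g+s-1$. Its dilatation is the Perron--Frobenius eigenvalue of the path. Conversely, every affine pseudo-Anosov map of a translation surface that fixes an outgoing horizontal separatrix arises from a closed path in a reduced Rauzy diagram. The relation between labels and separatrices that we use next is studied in detail by Boissy~\cite{Bo}.

\begin{proof}[Proof of Corollary~\ref{rauzy}]
Consider the suspension of a labelled interval exchange $T$. The left endpoints of all its intervals but the first lie on the $d-1$ incoming vertical half-leaves at the marked points, one on each. This labels these half-leaves. A step of Rauzy--Veech induction does not change the label of the first interval. For every other label, it either keeps the left endpoint of the corresponding interval or replaces it by its preimage under $T$. So the labelling of the half-leaves is unchanged.

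It follows that a closed path in the reduced diagram lifts to a closed path in the labelled diagram if and only if its pseudo-Anosov map fixes all these half-leaves, that is, if and only if the map is rotationless. In this case, $k=2d-2$ by~(\ref{count}), and Theorem~\ref{general} gives the lower bound.

The curves of a chain can be oriented so that all intersections of $\alpha$ with $\beta$ are positive. So the Coxeter mapping class of $A_d$ is affine on a translation surface. It is rotationless and satisfies $2g+s-1=d$, so it arises from a closed path in a labelled diagram on $d$ letters. It attains the bound by Proposition~\ref{examples}.
\end{proof}

\section{Surfaces with punctures and nonorientable surfaces}
\label{punctures}

Liechti suggested that his minimal Penner dilatations could also be determined on surfaces with at most four punctures~\cite{Li}. Theorem~\ref{general} does this among all rotationless maps.

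\begin{cor}
Let $g\ge1$, and let $\lambda$ be the minimal dilatation among rotationless pseudo-Anosov maps on the surface of genus $g$ with $p$ punctures. For $p=1,2,3,4$, the number $\sqrt\lambda-1/\sqrt\lambda$ equals
$$2\cos\left(\frac{\pi}{2g+1}\right),\qquad 2\cos\left(\frac{\pi}{2g+2}\right),\qquad 2\cos\left(\frac{\pi}{4g+2}\right),\qquad 2,$$
respectively. For all $p\ge4$, we have $\lambda\ge3+2\sqrt2$.
\end{cor}

\begin{proof}
The trees $A_{2g}$, $A_{2g+1}$, $D_{2g+2}$ and $\widetilde D_{2g+2}$ have $2g$, $2g+1$, $2g+2$ and $2g+3$ vertices, and each has a maximum matching of size $g$. Their Coxeter mapping classes therefore realise the four values. For $p\le2$, the lower bound follows from Theorem~\ref{general} and~(\ref{count}), since $s\ge p$. For $p\ge4$, it follows from~(iii). If $p=3$ and $\mu<2$, then (iii) shows that $s=3$ and that $\Gamma$ is of type $D$ or $E$. It has $n=2g+2$ vertices, so $h\ge2n-2=4g+2$.
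\end{proof}

\begin{cor}
A rotationless pseudo-Anosov map of a closed nonorientable surface has dilatation at least $3+2\sqrt2$.
\end{cor}

\begin{proof}
Every singularity has at least three prongs, all of which are fixed, so the map preserves the local orientation there. Its orientation-preserving lift to the orientation double cover is therefore rotationless. Suppose that $\mu<2$ for this lift. The number $s$ of its singularities is even, so $n=2g+s-1$ is odd by~(i) and~(\ref{count}). On the other hand, the deck involution exchanges the red classes with the blue classes, so $n$ is even. This is a contradiction.
\end{proof}

This constant is optimal: Liechti and Strenner showed that the minimal Penner dilatations of closed nonorientable surfaces of even genus converge to $3+2\sqrt2$~\cite{LS}.

The induction in Proposition~\ref{tree} uses $\mu<2$ at every stage. For maps with many singularities, it therefore gives the bound $3+2\sqrt2$ and no more, although one expects larger dilatations. All the minima found above are attained by Penner's construction, which suggests the following question.

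\begin{que}
On a surface of positive genus with any number of punctures, is the minimal dilatation among rotationless pseudo-Anosov maps attained by Penner's construction?
\end{que}

\end{document}
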